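\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\gf}{\mathfrak g}\newcommand{\kf}{\mathfrak k}\newcommand{\pf}{\mathfrak p}
\newcommand{\cT}{\mathcal T}\newcommand{\eps}{\varepsilon}
\newcommand{\wX}{\widetilde X}\newcommand{\wZ}{\widetilde Z}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

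\title[Torsion in the weight aspect]{Asymptotics of analytic and Reidemeister torsion in the weight aspect for arithmetic groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We fix a non-compact arithmetic locally symmetric manifold of any $\Q$-rank, and let the coefficients run through a ray of highest weights which is not fixed by the Cartan involution. We prove that the regularized analytic torsion and the Reidemeister torsion both agree with the $L^2$-torsion, up to a power saving. For groups of deficiency one we deduce that the torsion in the cohomology of suitable principal congruence subgroups grows exponentially in the weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected, almost $\Q$-simple algebraic group over $\Q$. Let $K\subset G(\R)$ be a maximal compact subgroup, with Cartan involution $\theta$. Put $\wX=G(\R)/K$, $d=\dim\wX$ and $\delta(G)=\rk G-\rk K$. Let $\Gamma\subset G(\Q)$ be a neat arithmetic subgroup and $X=\Gamma\backslash\wX$. Fix a dominant weight $\lambda$, and let $(\tau_m,V_m)$ be the irreducible complex representation of highest weight $m\lambda$. We always assume that
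\begin{equation}\label{nsd}
\tau_1\ncong\tau_1\circ\theta .
\end{equation}
The logarithm of the $L^2$-torsion is $\vol(X)\,t^{(2)}(\tau_m)$, where $t^{(2)}(\tau_m)$ does not depend on $\Gamma$. By \cite[Proposition 5.2]{BV} and \cite{MP2} it vanishes unless $\delta(G)=1$, and in that case
\begin{equation}\label{l2}
(-1)^{(d-1)/2}\,t^{(2)}(\tau_m)\sim c_\lambda\, m\dim\tau_m,\qquad c_\lambda>0 .
\end{equation}

Suppose first that $X$ is compact. Then the logarithm of the analytic torsion $T_X(\tau_m)$ equals $\vol(X)t^{(2)}(\tau_m)+O(e^{-cm})$. This is due to M\"uller \cite{Mu2} for hyperbolic $3$-manifolds, and to Bismut, Ma and Zhang \cite{BMZ} and M\"uller and Pfaff \cite{MP2} in general. By the Cheeger--M\"uller theorem the Reidemeister torsion behaves in the same way. Marshall and M\"uller \cite{MaM} and M\"uller and Pfaff \cite{MP3} deduced that the torsion in the cohomology of $\Gamma$ grows exponentially in $m\dim\tau_m$. These are the counterparts, in the weight aspect, of the results of Bergeron and Venkatesh \cite{BV} on towers of coverings.

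For non-compact $X$, the literature on the weight aspect is confined to hyperbolic manifolds. M\"uller and Pfaff \cite{MP1} obtained the leading term of the regularized analytic torsion, and M\"uller and Rochon \cite{MR1} compared this torsion with a Reidemeister torsion. In dimension $3$, Menal-Ferrer and Porti \cite{MFP} found the asymptotics of the Reidemeister torsion. Exponential growth of torsion in cohomology was obtained for Bianchi groups by Pfaff and Raimbault \cite{PR}, for principal congruence subgroups of large level, and by M\"uller and Rochon \cite{MR2}. Pfaff and Raimbault point out that they cannot carry out their argument in higher dimensions.

In higher rank, Matz and M\"uller \cite{MM1,MM3} defined the regularized analytic torsion $T_X(\tau)$ by means of Arthur's trace formula. In \cite{MM2,MM3} they determined its behaviour when the \emph{level} grows; see also \cite{Be,MR3}. The goal of this paper is to treat growing \emph{weights}, with no restriction on the rank. From now on $G$ is isotropic over $\Q$.

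\begin{theo}\label{thA}
Let $\Gamma$ be a neat congruence subgroup. There is $C>0$ such that
\[
\log T_X(\tau_m)=\vol(X)\,t^{(2)}(\tau_m)+O\big(m^{-1}(\log m)^C\dim\tau_m\big).
\]
\end{theo}

Our main result concerns the Reidemeister torsion. For a finite complex $C$ of finite dimensional Hilbert spaces put
\[
\log\cT(C)=\sum_j(-1)^j\log{\det}'(d_j),
\]
where $\det'$ is the product of the nonzero singular values. Fix a finite classifying complex for $\Gamma$, and a lift of each cell. For a representation $\varrho$ of $\Gamma$ with an inner product, let $\cT(\Gamma;\varrho)$ be the torsion of the cellular cochain complex. On $V_m$ we use the admissible inner product.

\begin{theo}\label{thB}
There is $\kappa_0>0$ such that, for every neat arithmetic group $\Gamma\subset G(\Q)$ and every unitary representation $\sigma$ of $\Gamma$ with finite image,
\[
\log\cT(\Gamma;\tau_m\otimes\sigma)=\dim\sigma\cdot\vol(X)\,t^{(2)}(\tau_m)+O\big(m^{1-\kappa_0}\dim\tau_m\big).
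\]
\end{theo}

To apply this to cohomology, assume that $\delta(G)=1$. Let $E$ be a Galois number field which splits $G$. Assume that all Galois conjugates of $\lambda$ satisfy \eqref{nsd}; this excludes finitely many proper subspaces. Let $M_m$ be the $\Gamma$-stable $\Z$-lattice in the $E$-form of $V_m$ which is defined in Section~\ref{s:prel}. Let $t_m$ be the sum of the numbers $|t^{(2)}(\cdot)|$ over the $[E:\Q]$ conjugates of $\tau_m$. By \eqref{l2}, $t_m\sim c\,m\rk M_m$ with $c>0$. Put
\[
\chi_{\tors}(\Gamma,M)=\sum_j(-1)^{j+(d+1)/2}\log|H^j(\Gamma,M)_{\tors}| .
\]
Write $G$ as the restriction of scalars of an absolutely almost simple group over a number field $F$. For $N$ prime to a fixed integer, let $\Gamma(N)$ be the kernel of $\Gamma\to G(\Z/N)$, and put $X(N)=\Gamma(N)\backslash\wX$. Let $\omega(N)$ be the number of prime factors of $N$.

\begin{theo}\label{thC}
Let $\delta(G)=1$.
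\begin{enumerate}
\item There are $N_0\ge1$, $C>0$ and $0<q<1$ such that, for all squarefree $N>1$ prime to $N_0$,
\[
\liminf_{m\to\infty}\sum_{j\equiv\frac{d+1}2\,(2)}\frac{\log|H^j(\Gamma(N),M_m)_{\tors}|}{\vol(X(N))\,t_m}\ge1-q^{\omega(N)}>0,
\]
\[
\limsup_{m\to\infty}\left|\frac{\chi_{\tors}(\Gamma(N),M_m)}{\vol(X(N))\,t_m}-1\right|\le Cq^{\omega(N)} .
\]
\item Suppose that $F$ is neither $\Q$ nor imaginary quadratic. If $\lambda$ lies outside finitely many hyperplanes, then for every neat $\Gamma$ and all large $m$ the groups $H^j(\Gamma,M_m)$ are finite, and
\[
\chi_{\tors}(\Gamma,M_m)=\vol(X)\,t_m\big(1+O(m^{-\kappa_0})\big).
\]
\end{enumerate}
\end{theo}

\begin{remark}
Part (1) applies to $\SL(4)$, and to the spin group of any isotropic rational quadratic form of signature $(p,p')$ with $pp'$ odd and $p+p'\ge4$. In particular it covers cusped arithmetic hyperbolic manifolds of all odd dimensions. For the principal congruence subgroup of level $3p$ in $\SL(4,\Z)$, with $p$ a large prime, it gives torsion of order at least $\exp(cp^{15}m^4)$ in the cohomology with coefficients in $\operatorname{Sym}^m\Z^4$, for all large $m$.
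\end{remark}

\begin{remark}
By \cite[\S2.2]{BV}, Theorem~\ref{thB} determines the asymptotics of
$\sum_j(-1)^j(\log R^j-\log|H^j(\Gamma,M_m)_{\tors}|)$ for every neat $\Gamma$, where $R^j$ is the covolume of the free part of $H^j$. We do not prove that the $R^j$ are always negligible, which is a question about denominators of Eisenstein classes. This is the reason for the restrictions in Theorem~\ref{thC}. As in the cocompact case, we do not isolate a single degree.
\end{remark}

We now describe the method, which starts from the scheme of \cite{MM2}. There the Mellin transform is cut in two. Large times are controlled by the spectral gap which comes from \eqref{nsd}. For small times only the identity and the unipotent elements are visible, and the unipotent contribution is smaller by a power of the level. In our situation the gap has size $m^2$, and the heat kernel lives on the scale $1/m$. Thus $m$ takes over the role of the level.

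Two difficulties arise. The first is that the individual heat traces are far larger than the torsion, so the unipotent terms cannot be estimated degree by degree. We show that the cancellation of local index theory persists along short unipotent loops. This gives Theorem~\ref{thA}.

The second is the passage to the Reidemeister torsion. We truncate $X$ at depth about $\log m$ and apply the Cheeger--M\"uller theorem to the double, a device used in \cite{MR1}. The gap is lost along the fold. For a randomly perturbed boundary, however, there are only $O(m^{-c}\dim\tau_m)$ small eigenvalues. To bound them from below, we use the gap on $X$ once more. It makes the complex of the double a homotopy retract of two copies of the boundary complex, which we estimate arithmetically.

Sections~\ref{s:prel} and~\ref{s:geo} contain what we need about the representations $\tau_m$ and about the ends of $X$. The cancellation is proved in Section~\ref{s:heat}, and Theorem~\ref{thA} in Section~\ref{s:reg}. The double is studied in Section~\ref{s:double} and the boundary in Section~\ref{s:bd}. The last two sections prove Theorems~\ref{thB} and~\ref{thC}.

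\section{Preliminaries}\label{s:prel}

Throughout, $m$ is large, $D=\dim\tau_m$ and $L=m\log m$. Constants may depend on $G,\Gamma,\lambda,\sigma$, but not on $m$. We write $A\prec B$ if $A\ll(\log m)^CB$ for some $C$.

Let $\gf=\kf\oplus\pf$ be the Cartan decomposition. Let $U$ be the compact form with Lie algebra $\kf\oplus i\pf$, with its Haar probability measure. The admissible inner product on $V_m$ is the $U$-invariant one. Let $v_1\in V_1$ be a unit highest weight vector, so that $v_m=v_1^{\otimes m}$ is one for $V_m$. Define $\mu\colon U\to\pf$ by
\[
\langle\mu(u),Y\rangle=\langle\tau_1(Y)uv_1,uv_1\rangle,\qquad Y\in\pf .
\]
This is the projection to $\pf$ of the coadjoint orbit of $\lambda$. Its distribution is $K$-invariant, so it makes sense in each tangent space of $X$. A zero of $\mu$ would be a $\theta$-fixed point of the orbit, contrary to \eqref{nsd}. Hence $|\mu|\asymp1$. This is the nondegeneracy condition of \cite{BMZ}.

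The next lemma is a standard use of coherent states, cf.\ \cite{Si}.

\begin{lem}\label{coh}
Let $Y_1,\dots,Y_d\in\pf$ be bounded and let $\Lambda\ge0$. The number of eigenvalues $\le\Lambda$ of $\sum_i\tau_m(Y_i)^2$ is at most
\[
2D\meas\Big\{u: m^2\sum_i\langle\mu(u),Y_i\rangle^2\le C(\Lambda+m)\Big\}.
\]
\end{lem}
\begin{proof}
Expanding $\Ad(u^{-1})Y_i$ in root vectors gives
\[
\tau_m(Y_i)uv_m=m\langle\mu(u),Y_i\rangle uv_m+\sum_{\alpha>0}c_\alpha(u)\,u\,\tau_m(E_{-\alpha})v_m .
\]
The $c_\alpha$ are bounded and $|\tau_m(E_{-\alpha})v_m|^2\ll m$. Let $v$ be a unit eigenvector with eigenvalue $\le\Lambda$. By Schur orthogonality, $D|\langle v,uv_m\rangle|^2du$ is a probability measure, for which $m^2\sum_i\langle\mu,Y_i\rangle^2$ has mean $\ll\Lambda+m$. So it gives mass at least $1/2$ to the set in the statement. Sum over an orthonormal family of such $v$ and use Bessel's inequality.
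\end{proof}

Call a vector in $\pf$ \emph{full} if its component in every simple factor of $\gf$ is nonzero.

\begin{lem}\label{sub}
There is $\kappa\in(0,1]$, depending only on $G$, such that
$\meas\{u:|\langle\mu(u),e\rangle|\le\eta\}\ll\eta^\kappa$,
uniformly for $e$ in a compact set of full vectors.
\end{lem}
\begin{proof}
The functions $\langle\mu,e\rangle$ are nonzero matrix coefficients of the adjoint representation. They lie in a finite dimensional space of real analytic functions on the compact connected group $U$, so their orders of vanishing are bounded. Apply the one-variable sublevel estimate locally, along a direction in which some derivative does not vanish.
\end{proof}

A matrix over a number field has \emph{height} at most $H$ if its entries have a common denominator $\le e^H$ in $\Z$, and all its conjugates have operator norm $\le e^H$.

\begin{lem}\label{basis}
There are $E$-rational bases of the $V_m$ with the following properties.
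\begin{enumerate}
\item The entries of $\tau_m(g)$ are polynomials of degree $m$ in the entries of $\tau_1(g)$, and the array of their coefficients has height $O(m)$.
\item The monomials of degree $O(m)$ in a fixed finite subset of $\gf(E)$ act by matrices of height $O(L)$, with a common denominator $e^{O(m)}$.
\item The coordinate norm and the suitably scaled admissible norm differ by a factor $e^{O(m)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The ring $\bigoplus_mV_m$, with the Cartan product, is the homogeneous coordinate ring of a flag variety. It is generated in degree one, and it is Cohen--Macaulay by Bott's theorem. So it is free over a polynomial ring in linear forms $x_1,\dots,x_k$, with a homogeneous basis $y_1,\dots,y_l$. Take the basis $x^ay_i$. Multiplication by a linear form is given by a fixed matrix of polynomials in the $x_j$. Applying this $m$ times gives (1). Differentiating gives (2), and averaging the coordinate norm over $U$ gives (3).
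\end{proof}

Let $M'_m$ be the $\mathcal O_E$-span of this basis, and let $M_m$ be the $\Gamma$-module which it generates. By (1) there is an integer $c\ge1$ with
\begin{equation}\label{sandwich}
M'_m\subset M_m\subset c^{-m}M'_m .
\end{equation}

\section{The geometry at infinity}\label{s:geo}

Let $P_0$ be a minimal rational parabolic subgroup, with unipotent radical $N_{P_0}$ and a rational Levi component, which we may assume to be $\theta$-stable. Let $A^+$ be the closed positive chamber of its split component, and let $o\in\wX$ be the base point. By reduction theory \cite{Bo}, $X$ is covered by the images of the sets $b\,\Omega\,a\cdot o$, which we call \emph{boxes}. Here $b$ runs over a finite subset of $G(\Q)$, the set $\Omega\subset P_0(\R)$ is compact, and $a$ runs over the points of a lattice which lie in $A^+$.

Put $\eps_\alpha=a^{-\alpha}\le1$, where $\alpha$ runs over the positive $\Q$-roots, \emph{counted with multiplicity}. Since $a^{-1}\Omega a$ stays bounded, the boxes have bounded diameter. Their volume is $O(\prod_\alpha\eps_\alpha)$. Let
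\[
\nu_r(x)=\#\{\gamma\in\Gamma:d(x,\gamma x)\le r\}.
\]

\begin{lem}\label{count}
There is $r_0>0$ such that the following holds for $r\le r_0$, and for $x$ within distance $1$ of a box. Every $\gamma$ counted by $\nu_r(x)$ lies in $bN_{P_0}b^{-1}$, and $g^{-1}\gamma g=1+O(r)$ if $x=g\cdot o$. Moreover
\[
\nu_r(x)\prod_\alpha\eps_\alpha\ll\prod_\alpha\max(\eps_\alpha,r),\qquad
(\nu_r(x)-1)\prod_\alpha\eps_\alpha\ll r^2 .
\]
\end{lem}
\begin{proof}
Fix a faithful rational representation, with an admissible inner product. The characteristic polynomial of $\gamma$ is integral, and its roots are close to the unit circle. For small $r_0$ they are therefore roots of unity, and $\gamma$ is unipotent by neatness. The singular values of $g^{-1}\gamma g$ are $1+O(r)$. Making this matrix triangular in an orthonormal basis shows that it is $1+O(r)$.

Thus $Y=\log(b^{-1}\gamma b)$ lies in a fixed lattice of $\gf(\Q)$, and $\Ad(a^{-1})Y=O(r)$. Its components of weight zero or of negative weight vanish, and its $\alpha$-component is $O(r/\eps_\alpha)$. This proves everything except the last estimate.

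If $\nu_r(x)>1$, the highest root $\beta$ has $\eps_\beta\ll r$. If $\beta$ has multiplicity at least $2$, we are done. If $\beta=\alpha+\alpha'$, we gain the further factor $\max(\eps_\alpha,r)\max(\eps_{\alpha'},r)\ll r$; when $\alpha=\alpha'$, this root has multiplicity at least $2$. In the remaining case $G=\SL(2)$, which is excluded by \eqref{nsd}.
\end{proof}

Exhaustion functions of the following kind go back to Raghunathan and Harder \cite{Ha}. Let $\chi$ be the sum of the positive roots.

\begin{lem}\label{exh}
There is a smooth proper function $\ell$ on $X$ such that $\ell=\log a^\chi+O(1)$ on each box, all covariant derivatives of $\ell$ of positive order are bounded, and $|\nabla\ell|\gg1$ outside a compact set.
\end{lem}
\begin{proof}
Choose a rational representation of $G$ with highest $\Q$-weight $\chi$, and a $\Gamma$-stable lattice in it. Put $\ell_0(g\cdot o)=-\log\min_v|g^{-1}v|$, where $v$ runs over the nonzero lattice vectors. This function is $\Gamma$-invariant and Lipschitz. Near a box we have $|g^{-1}v|\asymp|a^{-1}b^{-1}v|$, so $\ell_0=\log a^\chi+O(1)$.

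If $\ell_0$ is large, then $a^\alpha$ is large for some simple root $\alpha$. Let $H$ be the corresponding fundamental coweight. For a minimal vector $v$, the vector $b^{-1}v$ must then lie in the top eigenspace of $H$, which is $P_0$-stable. Hence, near the box, $\ell_0$ increases at the rate $\chi(H)>0$ along the flow $bp\cdot o\mapsto bp\exp(sH)\cdot o$, $p\in P_0(\R)$. Let $\ell$ be the convolution of $\ell_0$ with a smooth bi-$K$-invariant probability density of sufficiently small support.
\end{proof}

It follows that $\{\ell\le T\}$ meets $O(T^C)$ boxes, that $\vol\{\ell\ge T\}\ll e^{-cT}$, and that $e^{-C\ell}\ll\min_\alpha\eps_\alpha\ll e^{-c\ell}$. Fix $T_0$ large and put $X_0=\{\ell\le T_0\}$. Put $T_1=A\log m$, where the constant $A$ is so large that
\begin{equation}\label{deep}
\vol\{\ell\ge T_1-4\}\le m^{-d},\qquad \min_\alpha\eps_\alpha\le m^{-2}\ \text{ on }\{\ell\ge T_1-4\}.
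\end{equation}

\begin{lem}\label{random}
Let $c_1>0$. There is a random smooth function $\psi$ on $X$, with $\|\psi\|_{C^2}\le c_1$ and $|\nabla^j\psi|\ll_jm^{(j-2)/2}$ for $j\ge2$, which has the following property. If $x$ lies in a box, $|\ell(x)-T_1|\le2$, $v\in T_xX$ and $m^{-1/2}\le\eta\le1$, then
\[
\operatorname{Prob}\big(|\nabla\psi(x)-v|\le\eta\big)\prec\eta^d\prod_\alpha\max(\eps_\alpha,\eta)^{-1}.
\]
\end{lem}
\begin{proof}
Cover each relevant box by a bounded number of balls of radius $r_0/8$. We treat one such ball, and conjugate so that $b=1$. By Lemma~\ref{count}, a function on the concentric ball of radius $r_0/2$ descends to $X$ as soon as it is invariant under $\Gamma\cap N_{P_0}$. Write $\wX$ as the product of $N_{P_0}(\R)$ and the symmetric space of the Levi component. We use two kinds of functions.

The first kind consists of local coordinates on the second factor. For the second kind, let $\eps\ge m^{-1/2}$ be one of the numbers $\eps_\alpha$. The root spaces with $\eps_\beta<\eps$ span a rational normal subgroup $N^\eps$ of $N_{P_0}$, for which there are finitely many possibilities. Take the functions $\eps^2f$, where $f$ runs over the components of a fixed Euclidean embedding of the compact nilmanifold $(\Gamma\cap N_{P_0})N^\eps(\R)\backslash N_{P_0}(\R)$. Their derivatives of order $j$ on $\wX$ are $O(\eps^{2-j})$.

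Multiply these functions by a cutoff on $X$ with bounded derivatives, equal to $1$ on the small ball. It is obtained by smoothing the distance function. Altogether we get $n\prec1$ functions $\psi_i$. Put $\psi=(c/n)\sum\xi_i\psi_i$, where $c$ is small and the $\xi_i$ are independent and uniform in $[-1,1]$.

Fix a small ball containing $x$, and condition on the variables of the other balls. The components of $\nabla\psi(x)$ in the root directions with $\eps_\alpha=\eps$ involve only the functions of size at most $\eps$. On the variables of size exactly $\eps$ they depend through a surjective linear map, whose singular values are $\gg\eps/n$. Reveal the variables in order of increasing size. Each root direction contributes a factor $\prec\min(1,\eta/\eps_\alpha)$ to the probability, and each Levi direction a factor $\prec\eta$.
\end{proof}

\section{Heat kernels}\label{s:heat}

Fix a smooth nondecreasing function $f$ with $f(y)=y$ for $y\le1/2$ and $f(y)=1$ for $y\ge1$. Let $T\in[T_1,T_1+1]$, and let $\psi$ be as above, with $c_1$ small. Put $w=\ell+\psi$ and
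\[
Z=\{(x,s)\in X\times\R: s^2=f(T-w(x))\}.
\]
This closed hypersurface is the double of $\{w\le T\}$, and we give it the induced metric. The projection $\varphi\colon Z\to X$ is a local isometry over $\{w\le T-1\}$. Let $\wZ\subset\wX\times\R$ be the preimage of $Z$. Its defining function has bounded Hessian, and its gradient is bounded below. So the second fundamental form and the curvature of $\wZ$ are bounded, and its injectivity radius is bounded below, uniformly in $m$. We pull back $\nu_r$, and the flat bundle of $\tau_m\otimes\sigma$ with its metric, to $Z$.

Let $W$ be $X$ or $Z$, with $\varphi=\mathrm{id}$ in the first case. For an orthonormal frame $e_i$ put $c_i=e^i\wedge-\iota_{e_i}$ and $\hat c_i=e^i\wedge+\iota_{e_i}$. These operators generate $\operatorname{End}(\Lambda^*T^*W)$, which we filter by degree. If $\nabla$ is the canonical unitary connection, then $d+d^*=\sum c_i\nabla_i+\sum\hat c_i\,\tau_m(d\varphi\,e_i)$. The curvature of $\nabla$ on the coefficients is $-\tau_m([d\varphi\,e_i,d\varphi\,e_j])$. Squaring gives
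\begin{equation}\label{boch}
\Delta=\nabla^*\nabla+Q+R,\qquad Q=\sum_i\tau_m(d\varphi\,e_i)^2,\qquad R=R_0+\sum_{k\ge1}R_k\otimes\tau_m(Y_k).
\end{equation}
Here $(Y_k)$ is an orthonormal basis of $\gf$ and all $R_k$ are bounded. The degree of $R_0$ is at most $4$, and that of the other $R_k$ is at most $2$. In particular $\|R\|\ll m$.

Where $\varphi$ is a local isometry, Lemma~\ref{coh} gives $Q\ge cm^2$. Hence on $X$ and on $\wX$ we have
\begin{equation}\label{gap}
\Delta\ge cm^2,\qquad \|e^{-t\Delta}(x,y)\|\le e^{-cm^2t}p_t(x,y),
\end{equation}
where $p_t$ is the scalar heat kernel. Put
\[
k_W(t,x)=\sum_p(-1)^pp\,\tr e^{-t\Delta_p}(x,x),\qquad q_t(x)=\tr e^{-tQ(x)},
\]
where the last trace is over the coefficients. Define $k_{\wX}(t)$ and $k_{\wZ}(t,x)$ in the same way.

For $t\le1/m$ we put $r=\sqrt t\,\log(m/t)$. We call a term \emph{negligible} if it is $O_n((t/m)^n)$ for every $n$.

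\begin{prop}\label{cancel}
Let $t\le1/m$. Up to negligible terms,
\begin{align}
\Big|\int_Z(k_Z-k_{\wZ})(t,x)\,dx\Big|&\ll(r+tm)^{d-1}t^{-d/2}\int_Z(\nu_r-1)q_t,\label{cZ}\\
\Tr e^{-t\Delta_Z}&\ll t^{-d/2}\int_Z\nu_rq_t.\label{tZ}
\end{align}
For $x\in X$ with $\ell(x)\ll\log(m/t)$ we have, again up to negligible terms,
\begin{equation}\label{cX}
|k_X(t,x)-k_{\wX}(t)|\ll(r+tm)^{d-1}t^{-d/2}(\nu_r(x)-1)\,De^{-cm^2t}.
\end{equation}
\end{prop}
\begin{proof}
We use the Feynman--Kac formula, as in Bismut's proof of the local index theorem; see \cite{Bi} and \cite[Chapter 7]{Hs}. It expresses $k_W(t,x)$ as an integral over Brownian loops $(x_s)_{0\le s\le t}$ at $x$, for a measure of total mass $p_t(x,x)$. The integrand is
\[
\operatorname{Str}(\mathcal N\,\mathcal M\,\mathcal H).
\]
Here $\mathcal N$ is the number operator, $\mathcal H$ is the inverse holonomy, and $\mathcal M$ is the ordered exponential of $-(Q+R)$, transported to $x$. The integrand is $O(D)$, because $Q\ge0$ and $t\|R\|\ll1$. The loops which lift to loops in the $\Gamma$-cover give $k_{\widetilde W}$.

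\emph{Step 1: most loops are short and have small holonomy.} Near a lift of $x$ choose an orthonormal frame whose connection form is bounded and has derivative $O(m^{1/2})$. On $\wZ$ it is obtained by projecting a frame of $\wX\times\R$. Run each half of the loop starting from $x$. Call the loop good if both halves, lifted to $\widetilde W$, stay within distance $r/2$ of their starting point, and have parallel transport $1+O(r)$ in this frame.

The parallel transport is a martingale with quadratic variation $O(t)$, plus a drift of size $O(tm^{1/2})=O(r)$. So the conditions fail on a set of Wiener measure $O(e^{-cr^2/t})$. Each half of the loop has density $p_{t/2}(x_{t/2},x)$ with respect to Wiener measure. By Lemma~\ref{count} and the Gaussian bound on $\widetilde W$, this density is $\ll t^{-d/2}e^{C\ell(x)}$. Hence the other loops are negligible.

A good loop is closed up by an element $\gamma$ which is counted by $\nu_r(x)$. By Lemma~\ref{count}, $d\gamma$ is $1+O(r)$ in our frame. On $\wZ$ we use here that the normal vector is Lipschitz. So the holonomy of a good loop on $T_xW$ is $\exp(Y)$, with $Y\in\mathfrak{so}(d)$ and $|Y|\ll r$.

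\emph{Step 2: cancellation.} Expand $\mathcal M$ in powers of $R$. A term with $n$ insertions is an integral over a simplex of volume $t^n/n!$. Its integrand is a sum of at most $C^n$ products of a supertrace on $\Lambda^*T^*_xW$ and a trace on the coefficients. Suppose that $n_0$ of the insertions are $R_0$ and that $n_1=n-n_0$ are of the other kind. Put $j=2n_0+n_1$.

The supertrace vanishes in degrees below $2d$. Both $\mathcal N$ and the action of $Y$ have degree $2$, and the insertions have total degree at most $2j$. Expanding $\exp(Y)$, we find that the supertrace is $\ll C^nr^{\max(d-1-j,0)}$.

For the other trace, approximate the ordered exponential of $-Q$ by $l$ factors $e^{-(t/l)Q(x_s)}$. Each has Schatten $l$-norm $q_t(x_s)^{1/l}$. By H\"older's inequality and the inequality of the means, the trace is at most $(Cm)^{n_1}t^{-1}\int_0^tq_t(x_s)\,ds$.

Since $t^nm^{n_1}\le(r+tm)^j$ and $r+tm\le2$, summing over $n$ gives
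\[
|\operatorname{Str}(\mathcal N\mathcal M\mathcal H)|\ll(r+tm)^{d-1}\,\frac1t\int_0^tq_t(x_s)\,ds
\]
for good loops.

\emph{Step 3: integration.} The loops at $x$ which do not lift have mass $\sum_{\gamma\ne1}p_t^{\widetilde W}(x,\gamma x)$. Up to a negligible term this is $\ll t^{-d/2}(\nu_r(x)-1)$. On $X$ we have $q_t\ll De^{-cm^2t}$, which gives \eqref{cX}. On $Z$ we also integrate over $x$. The resulting measure on loops is invariant under rotation of the time parameter, and so is the condition of not lifting. We may therefore replace $q_t(x_s)$ by $q_t(x_0)$, which gives \eqref{cZ}. The same argument, without the cancellation, gives \eqref{tZ}.
\end{proof}

\section{The regularized analytic torsion}\label{s:reg}

We prove Theorem~\ref{thA}. Let $\Gamma=G(\Q)\cap K_f$. Let $h_t$ be the function on $G(\R)$ obtained by summing the traces of the heat kernels on $p$-forms with the weights $(-1)^pp$. Let $J^T(t)$ be the truncated geometric side of Arthur's trace formula, applied to the product of $h_t$ and the normalized characteristic function of $K_f$. It is a polynomial in $T$, of degree at most the $\Q$-rank. Its value $J(t)$ at a fixed point is the alternating sum of the regularized traces, and by definition \cite{MM1,MM2,MM3}
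\[
\log T_X(\tau_m)=\frac12\operatorname{FP}_{s=0}\frac1{s\Gamma(s)}\int_0^\infty J(t)t^{s-1}dt .
\]
Replacing $J(t)$ by $k_{\wX}(t)=h_t(1)$ gives $t^{(2)}(\tau_m)$.

We use the following theorem of Finis and Lapid \cite[Theorem 7.1]{FL}. Let $X^T\subset X$ be Arthur's truncated domain, and let $d(T)$ be the smallest value of a simple root on $T$. For large $d(T)$,
\begin{equation}\label{FL}
\Big|J^T(t)-\int_{X^T}k_X(t,x)\,dx\Big|\le\|h_t\|\,(1+|T|)^Ce^{-d(T)},
\end{equation}
where $\|\cdot\|$ is a fixed finite sum of $L^1$-norms of derivatives.

By \eqref{gap}, the heat kernels have $L^1$-norm $O(D)$. On $G(\R)$ they satisfy a heat equation with a constant matrix potential of size $O(m^2)$. Interior estimates on the scale $\min(\sqrt t,1/m)$ then give $\|h_t\|\ll(m+1/t)^C$.

Restrict $T$ to a line through the fixed point, with direction in the open chamber and parameter $y$. Let $y\in[S,2S]$, where $S=A'(t+\log(m+1/t))$ and $A'$ is large. Then $\ell\ll S$ on $X^T$, and $\vol(X\smallsetminus X^T)\ll e^{-cS}$. So both the right hand side of \eqref{FL} and $\vol(X\smallsetminus X^T)|h_t(1)|$ are $O((m+1/t)^{-2}e^{-t})$.

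For $t\le1/m$, we obtain from \eqref{cX} and the last estimate of Lemma~\ref{count}
\[
|J^T(t)-\vol(X)h_t(1)|\ll D\sqrt t\,e^{-c'm^2t}\log^C(m/t)+(m+1/t)^{-2}.
\]
For $t\ge1/m$, \eqref{gap} bounds $k_X$ and $k_{\wX}$ on $X^T$ by $m^Ce^{CS-cm^2t}$. So the same difference is $O(m^{-2}e^{-t})$.

The value at $0$ of a polynomial of bounded degree is at most a constant times its supremum on $[S,2S]$. Hence these bounds hold for $J(t)$ itself. Their integral against $dt/t$ converges and is $\prec D/m$. This proves Theorem~\ref{thA}.\qed

\section{The analytic torsion of the double}\label{s:double}

The part of $\wZ$ above a unit ball of $\wX$ has bounded volume. So the integral over $Z$ of a nonnegative function on $X$ is bounded by a constant times the integral, over $\{\ell\le T_1+3\}$, of its supremum on unit balls. By Lemma~\ref{count},
\begin{equation}\label{nuZ}
\int_Z(\nu_r-1)\prec r^2\qquad(r\le r_0).
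\end{equation}

\begin{lem}\label{choice}
One can choose $T$ and $\psi$ so that, for all $m^{-2}\le t\le m^{-1}$,
\[
\int_Z(\nu_r-1)q_t\prec D\sqrt t\,(m\sqrt t)^{-(d-1+\kappa)} .
\]
\end{lem}
\begin{proof}
Choose $T$ uniformly in $[T_1,T_1+1]$, independently of $\psi$. Enlarge $r$ to $5\sqrt t\log m$. By monotonicity we then need only $O(\log m)$ dyadic values of $t$. By Markov's inequality it suffices to bound the expectation for each of them. Put
\[
I(\eta)=\int_Z(\nu_r-1)\meas\{u:|d\varphi^*\mu(u)|\le\eta\}.
\]
We claim that
\begin{equation}\label{EI}
\mathbb E\,I(\eta)\prec r\eta^{d-1+\kappa}\qquad(\eta\ge m^{-1/2}).
\end{equation}
By \eqref{nuZ} we may assume that $\eta$ is smaller than a suitable constant.

Let $(n_X,n_s)$ be the unit normal of $Z$. Then $|n_s|\gg|s|$, and
\[
|d\varphi^*\mu|^2=|\mu|^2-\langle\mu,n_X\rangle^2\ge\max\big(n_s^2|\mu|^2,\ \dist(\mu,\R n_X)^2\big).
\]
Since $|\mu|\asymp1$, the condition $|d\varphi^*\mu|\le\eta$ implies the first two of the following statements:
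\[
|s|\ll\eta,\qquad \dist(\nabla w,\R\mu)\ll\eta,\qquad|\langle\mu,e\rangle|\ll\eta .
\]
In the third, $e$ is defined as follows. For each $b$ fix an element $\gamma\ne1$ of $\Gamma$ in the $b$-conjugate of the highest root group. Let $e$ be the unit vector at $x$ in the direction of the Killing field $\log\gamma$. By \eqref{deep}, $\gamma$ moves $x$ by $O(m^{-2})$. As $w$ is $\gamma$-invariant with bounded Hessian, $\langle\nabla w,e\rangle\ll m^{-2}$. So the third statement follows from the second. Since $G$ is almost $\Q$-simple, $\log\gamma$ has a nonzero nilpotent component in each simple factor. Thus, in the frame given by the box, $e$ lies in a fixed compact set of full vectors. It does not depend on $\psi$.

By the coarea formula, averaging over $T$ turns the integral over $Z$ into an integral over $\{|\ell-T_1|\le2\}\times\R$, with bounded density. The first condition contributes a factor $\eta$. The third contributes $\eta^\kappa$, by Lemma~\ref{sub}. For fixed $x$ and $u$, the second confines $\nabla\psi(x)$ to $O(1/\eta)$ balls of radius $\eta$. Lemmas~\ref{count} and~\ref{random} now give
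\[
\mathbb E\,I(\eta)\prec\eta^{d+\kappa}\sum_{\text{boxes}}\ \prod_\alpha\frac{\max(\eps_\alpha,r)}{\max(\eps_\alpha,\eta)} .
\]
The number of boxes is $\prec1$. Each factor is $\prec1$, and the factor of the highest root is $r/\eta$. This proves \eqref{EI}.

Finally, Lemma~\ref{coh} gives
\[
\int_Z(\nu_r-1)q_t\ll D\int_0^\infty I\big(C\sqrt{\Lambda+m}/m\big)\,te^{-t\Lambda}\,d\Lambda .
\]
Since $m\le1/t$, the lemma follows from \eqref{EI}.
\end{proof}

We fix this choice of $Z$ and put $B=Dm^{-\kappa/2}$.

\begin{prop}\label{dbl}
The number of eigenvalues $\Lambda<1$ of $\Delta_Z$ is $\prec B$. The analytic torsion $T_Z$ of $Z$ satisfies
\[
\big|\log T_Z-2\dim\sigma\cdot\vol(X)t^{(2)}(\tau_m)\big|\prec D+\sum_{0<\Lambda<1}\log(1/\Lambda).
\]
\end{prop}
\begin{proof}
Let $t=1/m$. Where $\nu_r=1$, the map $\varphi$ is a local isometry by \eqref{deep}, so $q_t\ll De^{-cm}$. Elsewhere $\nu_r\le2(\nu_r-1)$. Hence \eqref{tZ} and Lemma~\ref{choice} give
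\[
\Tr e^{-\Delta_Z/m}\prec B,
\]
which proves the first assertion.

Cut the Mellin transform at $t=1/m$. For $\Lambda>0$ we have
\[
\int_{1/m}^\infty e^{-t\Lambda}\frac{dt}t\ll e^{-\Lambda/m}\log m+\log^+(1/\Lambda).
\]
So the large times contribute an acceptable error. Subtracting the kernel costs $O(\log m)$ for each zero eigenvalue, which is also acceptable. By \eqref{gap}, the large times contribute $O(1)$ to the $L^2$-torsion.

For small times, first consider $k_Z-k_{\wZ}$. On $[m^{-2},m^{-1}]$ we have $r+tm\prec tm$, so by Lemma~\ref{choice} the right hand side of \eqref{cZ} is $\prec D$. For $t\le m^{-2}$ it is $\ll D\sqrt t\log^C(m/t)$, by \eqref{nuZ}. The total contribution is $\prec D$.

It remains to consider $k_{\wZ}$. Where $\ell\le T_1-3$, the unit ball in $\wZ$ is isometric to one in $\wX$. There $k_{\wZ}-k_{\wX}\ll Dt^{-d/2}e^{-c/t}$, by the Feynman--Kac formula. Elsewhere, multiply the metric by $m^2$. By Lemma~\ref{random} and \eqref{boch}, the geometry of $\wZ$ and the coefficients of $m^{-2}\Delta$ are then bounded, with all their derivatives. So the local heat expansion holds uniformly for $t\le m^{-2}$. The regularized integral of $k_{\wZ}(t,x)$ over $(0,1/m]$ is therefore $\prec m^dD$, and so is that of $k_{\wX}$. By \eqref{deep}, the regions $\ell\ge T_1-3$ of $Z$ and of $X$ contribute $\prec D$.
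\end{proof}

\section{Bounds for the boundary complex}\label{s:bd}

All cochain complexes have coefficients in $\tau_m\otimes\sigma$. We enlarge $E$ so that $\sigma$ and its eigenvalues are defined over it. By Lemma~\ref{basis}, a matrix of height $O(L)$ has admissible norm $e^{O(L)}$.

We use the following consequence of the multiplicativity of torsion \cite{Mi}. Let $C\to C'$ be an isomorphism whose determinant has absolute value $1$ in each degree, or a map induced by a homotopy equivalence of finite based free $\Z\Gamma$-complexes. Suppose that the induced map on cohomology and its inverse have norm $e^{O(L)}$. Then
\begin{equation}\label{iso}
\log\cT(C)=\log\cT(C')+O(L\dim H^*(C)).
\end{equation}
In the second case this uses that the Whitehead group of $\Gamma$ vanishes \cite{FJ}.

Call a Hilbert complex \emph{thin} if $\dim H^*\ll B$ and, for some constant $C$,
\[
\sum_s\log^+(e^{-CL}/s)\ll BL,
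\]
where $s$ runs over the nonzero singular values of the differential. We say that $C'$ \emph{dominates} $C$ if there are chain maps $f\colon C\to C'$ and $g\colon C'\to C$, and a homotopy $k$ with $1-gf=dk+kd$, all of norm $e^{O(L)}$. For de Rham complexes we use graph norms. The next lemma follows an argument of Gromov and Shubin \cite{GS}. We write $A^+$ for the Moore--Penrose inverse of $A$, and $s_i$ for singular values in decreasing order.

\begin{lem}\label{dom}
A complex which is dominated by a thin complex is thin.
\end{lem}
\begin{proof}
The map $f$ is injective on cohomology. On $\im d$, the operator $k+g\,d'^+f$ is a right inverse of $d$, and $d^+$ is its composition with an orthogonal projection. Hence $s_i(d^+)\le e^{O(L)}(1+s_i(d'^+))$.
\end{proof}

\begin{lem}\label{circle}
Fix a unipotent $\gamma\in\Gamma$, $\gamma\ne1$, and put $A_\gamma=(\tau_m\otimes\sigma)(\gamma)-1$. Then $\dim\ker A_\gamma\ll B$ and $|\log\det'A_\gamma|\ll BL$. There is a matrix $h$ of height $O(L)$ with $A_\gamma hA_\gamma=A_\gamma$ and $hA_\gamma h=h$.
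\end{lem}
\begin{proof}
Complete $\log\gamma$ to a rational $\mathfrak{sl}_2$-triple, and let $\mathsf e,\mathsf h,\mathsf f$ be its image under $\tau_m$. Then $\mathsf e$ is nilpotent of order $O(m)$. On an eigenspace of $\sigma(\gamma)$ with eigenvalue $\zeta\ne1$, the determinant of $A_\gamma$ is $(\zeta-1)^{O(D)}$. Its inverse is the power series $(\zeta\exp\mathsf e-1)^{-1}$, which has height $O(L)$ by Lemma~\ref{basis}. So we may assume that $\sigma=1$. Then $A_\gamma=\mathsf e\,v$, where $v=(\exp\mathsf e-1)/\mathsf e$ is unipotent and $v^{\pm1}$ has height $O(L)$. By \eqref{iso} we may replace $A_\gamma$ by $\mathsf e$.

After conjugation by a fixed element of $G(\R)$, the triple is compatible with $\theta$, and its semisimple element is a full vector of $\pf$. The number of irreducible $\mathfrak{sl}_2$-summands of $V_m$ is at most the number of eigenvalues $\le1$ of $\mathsf h^2$. By Lemmas~\ref{coh} and~\ref{sub} it is $O(B)$. On a summand $\operatorname{Sym}^j$ we have $\det'\mathsf e=j!$, with $j\ll m$. The conjugation changes $\log\det'$ by $O(BL)$, by \eqref{iso}. This proves the first two assertions.

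Return to the rational triple. The eigenvalues of $\mathsf h$ are integers $O(m)$, and those of the Casimir operator are $j(j+2)$ with $j\ll m$. By Lagrange interpolation, their spectral projections are polynomials of degree $O(m)$, whose denominators divide a fixed power of $(Cm)!$. On each joint eigenspace, $\mathsf{ef}$ is zero or a product of two integers $O(m)$. Let $h$ be $0$ in the first case and $\mathsf f(\mathsf{ef})^{-1}$ in the second. It has height $O(L)$ by Lemma~\ref{basis}.
\end{proof}

\begin{prop}\label{bd}
The complex $C(\partial X_0)$ is thin, and $|\log\cT(C(\partial X_0))|\ll BL$.
\end{prop}
\begin{proof}
We first rebuild the boundary from circles, in the spirit of \cite{ABFG}. Over $X$, the manifold $\partial X_0$ is homotopy equivalent to the Borel--Serre boundary \cite{BS}. So the chain complex of its $\Gamma$-cover is obtained, by finitely many shifts and mapping cones, from free resolutions of the modules $\Z[\Gamma/\Gamma_P]$. Here $P$ is a proper rational parabolic subgroup and $\Gamma_P=\Gamma\cap P$.

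Let $\Gamma_{N_P}$ be the intersection of $\Gamma$ with the unipotent radical, and let $\gamma$ be a primitive element of its centre. The groups $\Gamma_P/\Gamma_{N_P}$ and $\Gamma_{N_P}/\langle\gamma\rangle$ have finite classifying spaces. So $\Z[\Gamma/\Gamma_P]$ is obtained in the same way from $\Z[\Gamma/\langle\gamma\rangle]$, which is resolved by $\gamma-1\colon\Z\Gamma\to\Z\Gamma$.

By \eqref{iso} and Lemma~\ref{dom}, we may therefore replace $C(\partial X_0)$ by a complex with a filtration of bounded length and differential $d=d_0+d_1$. Here $d_0$ is a direct sum of shifts of the maps $\pm A_\gamma$, while $d_1$ strictly raises the filtration and has height $O(m)$.

Let $h$ be the direct sum of the matrices of Lemma~\ref{circle}, with the corresponding signs, regarded as a map of degree $-1$. Then $\Pi=1-d_0h-hd_0$ is a projection of rank $O(B)$, with kernel $\im h\oplus\im d_0$. The map $g=1+d_1h$ is unipotent, and $g^{\pm1}$ has height $O(L)$. For $x\in\im h$ we have $gx=x$ and $gd_0x=dx$. Hence $\tilde d=g^{-1}dg$ agrees with $d_0$ on $\ker\Pi$, which is thus an acyclic subcomplex. In particular $\dim H^*\ll B$, and we may replace $d$ by $\tilde d=d_0+\tilde d\,\Pi$.

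Put $S=(1-d_0h)\tilde d\,\Pi$. The map $1-h\tilde d\,\Pi$ is invertible, and
\[
\tilde d\,(1-h\tilde d\,\Pi)=d_0+S .
\]
On its image, $d_0+S$ has the right inverse $h+\Pi S^+(1-d_0h)$. Therefore $s_i(\tilde d^+)\le e^{O(L)}(1+s_i(S^+))$. The matrix $S$ has rank $O(B)$ and height $O(L)$. By the product formula, a nonzero minor of $S$ has absolute value at least $e^{-O(BL)}$. So $\det'S\ge e^{-O(BL)}$, while each singular value of $S$ is at most $e^{O(L)}$. It follows that $\sum_i\log^+s_i(S^+)\ll BL$, and the complex is thin.

Since $\tilde d-d_0$ has rank $O(B)$, the singular values of $\tilde d$ and $d_0$ interlace up to a shift by $O(B)$. All of them are at most $e^{O(L)}$, and the nonzero ones of $d_0$ are at least $e^{-O(L)}$. By thinness, the $O(B)$ smallest nonzero ones of $\tilde d$ have product at least $e^{-O(BL)}$. Hence $\log\det'\tilde d=\log\det'd_0+O(BL)$ in each degree, and Lemma~\ref{circle} completes the proof.
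\end{proof}

\section{Proof of the main result for the Reidemeister torsion}

We use de Rham's theorem in the following form. For a smoothly triangulated manifold there are chain maps, in both directions, between the simplicial cochains and the forms which are locally $L^2$ together with their differential. They are inverse up to homotopy, and the maps and homotopies are local and locally bounded for the graph norm. They come from the \v Cech--de Rham complex of the cover by stars \cite[\S9]{BT}, with the $L^2$-bounded Poincar\'e operators of \cite{IL}. The construction applies to any flat bundle. On a fixed compact set our metric varies by a factor $e^{O(m)}$ on each star, so all norms are $e^{O(m)}$.

\begin{lem}\label{null}
The complexes $C(X_0)$ and $C(X_0,\partial X_0)$ are thin, and the logarithms of their torsions differ by $O(BL)$.
\end{lem}
\begin{proof}
Let $\iota\colon C(X_0,\partial X_0)\to C(X_0)$ be the inclusion. Extend a relative cochain by zero, pass to a compactly supported form on $X$, pass back to a cochain, and restrict to $X_0$. This map is homotopic to $\iota$, and it factors through the $L^2$ de Rham complex of $X$. By \eqref{gap}, that complex has the bounded contraction $d^*\Delta^{-1}$. So $\iota$ is null-homotopic, by a homotopy of norm $e^{O(m)}$.

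The homotopy defines a unipotent isomorphism from the cone of $\iota$ to $C(X_0)\oplus C(X_0,\partial X_0)[1]$. On the other hand, the cone is homotopy equivalent to $C(\partial X_0)$ over $\Z\Gamma$. Now apply Proposition~\ref{bd}, Lemma~\ref{dom} and \eqref{iso}.
\end{proof}

Let $Z_0$ be the double of $X_0$, with a fixed symmetric triangulation. Splitting cochains into even and odd parts gives $C(Z_0)\cong C(X_0)\oplus C(X_0,\partial X_0)$, with bounded distortion. Thus $C(Z_0)$ is thin, and
\begin{equation}\label{twice}
\log\cT(C(Z_0))=2\log\cT(C(X_0))+O(BL).
\end{equation}

The flow of $\nabla\ell/|\nabla\ell|^2$ identifies $\{T_0\le\ell\le T+1\}$ with $\partial X_0\times[T_0,T+1]$, with distortion $e^{O(T)}=m^{O(1)}$. Above each flow line, $Z$ is an arc of length $O(T)$. Reparametrizing these arcs gives a diffeomorphism $Z\cong Z_0$ with distortion $m^{O(1)}$. It moves the images of points in $X$ by $O(T)$, so it changes the fibre metric by $e^{O(mT)}=e^{O(L)}$.

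Hence the de Rham complex of $Z$ and $C(Z_0)$ dominate each other. By Lemma~\ref{dom} the former is thin. Since it has $\prec B$ eigenvalues below $1$, we get
\[
\sum_{0<\Lambda<1}\log(1/\Lambda)\prec BL .
\]

Our flat bundle is unimodular, and its metric induces a flat metric on the determinant. By the theorem of M\"uller \cite{Mu1} and Bismut and Zhang \cite{BZ}, $T_Z$ equals the Reidemeister torsion of $Z$, formed with $L^2$-orthonormal bases of harmonic forms. The torsion $\cT(C(Z_0))$ is the same Reidemeister torsion, formed with orthonormal bases of harmonic cochains. The two metrics on cohomology differ by $e^{O(L)}$, and the cohomology has dimension $O(B)$. So
\[
\log T_Z=\log\cT(C(Z_0))+O(BL).
\]
Together with \eqref{twice} and Proposition~\ref{dbl} this yields
\[
\big|\log\cT(C(X_0))-\dim\sigma\cdot\vol(X)t^{(2)}(\tau_m)\big|\prec m^{1-\kappa/2}D .
\]
By \eqref{iso}, $X_0$ may be replaced by any finite classifying complex. This proves Theorem~\ref{thB}, with $\kappa_0=\kappa/3$.\qed

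\section{Proof of the main result for the cohomology}

Let $\delta(G)=1$, and let $\Sigma$ be a lattice on which $\Gamma$ acts through a finite quotient.

\begin{prop}\label{acyc}
Suppose that $H^*(\Gamma_P,\Sigma\otimes M_m\otimes\Q)=0$ for all proper rational parabolic subgroups $P$ and all large $m$. Then $H^*(\Gamma,\Sigma\otimes M_m)$ is finite for large $m$, and
\[
\chi_{\tors}(\Gamma,\Sigma\otimes M_m)=\rk\Sigma\cdot\vol(X)\,t_m\big(1+O(m^{-\kappa_0})\big).
\]
\end{prop}
\begin{proof}
The rational cohomology of the boundary vanishes. By the proof of Lemma~\ref{null}, so does that of $X$. In particular the Euler characteristic of $X$ is zero, and the covolume of the lattice does not enter the torsion. By \cite[\S2.2]{BV}, the logarithm of the torsion is $\sum_j(-1)^{j+1}\log|H^j(\Gamma,\Sigma\otimes M_m)|$. Apply Theorem~\ref{thB} to each conjugate of $\tau_m$, and use \eqref{l2}.
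\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}(1)]
As in the simple trace formula, we remove the boundary by a cuspidality condition at a finite place. By strong approximation we can choose $N_0$ so that the following holds for squarefree $N$ prime to $N_0$. The group $G$ has semisimple reduction at the primes dividing $N$. The map $\Gamma\to G(\Z/N)$ is onto, and it sends each $\Gamma_{N_P}$ onto $N_P(\Z/N)$. For the last condition, only finitely many $\Gamma$-classes of $P$ have to be considered.

By \cite[Theorems 6.8, 7.1 and 8.3]{DL}, the characters in general position of an elliptic maximal torus $S$ give irreducible cuspidal representations of $G(\F_p)$. Their dimension is $|G(\F_p)|_{p'}/|S(\F_p)|$, and each arises from at most $|W|$ characters, where $W$ is the absolute Weyl group. So, after enlarging $N_0$, the cuspidal representations fill a proportion at least $1-q=1/(2|W|)$ of the regular representation of $G(\F_p)$.

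Decompose $\Q[G(\Z/N)]$ into the sum of the constituents which are cuspidal at some prime, and the sum of the others. Let $\Sigma_1$ and $\Sigma_2$ be the corresponding saturated sublattices. Then $\rk\Sigma_2\le q^{\omega(N)}[\Gamma:\Gamma(N)]$.

The index of $\Sigma_1\oplus\Sigma_2$ in the group ring is independent of $m$, and all the cohomology groups are generated by $O_N(D)$ elements. Hence Shapiro's lemma gives
\[
\log|H^j(\Gamma(N),M_m)_{\tors}|=\sum_{i=1,2}\log|H^j(\Gamma,\Sigma_i\otimes M_m)_{\tors}|+O_N(D).
\]

The nilpotent group $\Gamma_{N_P}$ has no invariants in $\Sigma_1$, so $H^*(\Gamma_{N_P},\Sigma_1\otimes\Q)=0$. It acts unipotently on $M_m$. Therefore Proposition~\ref{acyc} applies to $\Sigma_1$, and the first inequality follows.

For the second, note that the differentials of the complex for $\Sigma_2\otimes M_m$ have norm $O_N(e^{Cm})$, with $C$ independent of $N$. By \eqref{sandwich} and Hadamard's inequality,
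\[
\log|H^j(\Gamma,\Sigma_2\otimes M_m)_{\tors}|\le C'\rk\Sigma_2\cdot mD+O_N(D),
\]
with $C'$ independent of $N$. Since $mD\ll t_m$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}(2)]
Here units remove the boundary, as in Harder's work and in \cite{MR3}. Each complex place of $F$ contributes at least $1$ to $\delta(G)$. So $F$ has degree at least $2$ and a real place, and hence no CM subfield. By the theorem of Artin and Weil, a character $\prod_\iota\iota(x)^{n_\iota}$, where $\iota$ runs over the embeddings of $F$, is then trivial on a subgroup of finite index of $\mathcal O_F^\times$ only if all $n_\iota$ are equal.

For each proper standard parabolic subgroup choose a nontrivial $F$-rational central cocharacter $\varpi$ of its Levi component. For any rational conjugate $P$, it maps a subgroup of finite index of $\mathcal O_F^\times$ into the centre of $\Gamma_P/\Gamma_{N_P}$. By the theorems of van Est and Kostant, $H^*(\Gamma_{N_P},V_m)$ is a sum of irreducible representations of the Levi component, with highest weights $w(m\lambda+\rho)-\rho$ for certain $w\in W$. The units act on such a summand with the exponents
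\[
n_\iota=m\langle w_\iota\lambda_\iota,\varpi\rangle+O(1).
\]
Outside finitely many hyperplanes, the numbers $\langle w_\iota\lambda_\iota,\varpi\rangle$ are not all equal, for any $w$ and $\varpi$. For large $m$, some central element then acts on each summand by a scalar different from $1$. So $H^*(\Gamma_P,V_m)=0$, and the same holds for the Galois conjugates of $V_m$. Apply Proposition~\ref{acyc} with $\Sigma=\Z$.
\end{proof}

\end{document}
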